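\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb R}
\newcommand{\bD}{\mathbb D}
\newcommand{\bY}{\mathbb Y}
\newcommand{\bE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fS}{\mathfrak S}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sh}{\mathsf h}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\eGP}{e_{\rm GP}}
\newcommand{\eB}{e_{\rm Bog}}
\newcommand{\one}{\mathbf 1}
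\newcommand{\tw}{\tilde w}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Bogoliubov theory for mixtures]{Bogoliubov theory for miscible and immiscible Bose mixtures in the Gross--Pitaevskii limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ trapped bosons belonging to finitely many species of arbitrary masses, in the Gross--Pitaevskii limit. The interactions are radial and repulsive, and may have hard cores and infinite range. We determine each eigenvalue of the Hamiltonian up to an error $o(1)$, in terms of the Bogoliubov Hamiltonians attached to the Gross--Pitaevskii minimisers. No miscibility condition is imposed, so the minimisers may be many and degenerate; the ground state then selects those with the least zero-point energy. For miscible mixtures we also obtain condensation with the optimal rate and a norm approximation of the ground state. This proves, in a more general form, a conjecture of Michelangeli, Nam and Olgiati.
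\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

When several species of bosonic atoms are cooled in a common trap, each of them can condense. Depending on the repulsion between different species, the condensates overlap or separate in space \cite[Chapter 21]{PS}. In the second case they may break the symmetries of the trap \cite{GR}. We compute the low-energy spectrum in both situations, starting from the many-body Schr\"odinger operator.

Consider $S\ge1$ species with $N_\sigma=c_\sigma N$ particles, where the ratios $c_\sigma>0$ are fixed and sum to one. The Hilbert space is $\mathcal H_N=\bigotimes_{\sigma=1}^S L^2_{\rm sym}(\R^{3N_\sigma})$ and the Hamiltonian is
\begin{equation}\label{HN}
H_N=\sum_{i=1}^N\big(-\kappa_i\Delta_{x_i}+U_i(x_i)\big)+\sum_{i<j}N^2V_{ij}\big(N(x_i-x_j)\big).
\end{equation}
Here and below, a particle index in the place of a species index stands for the species of that particle. The number $\kappa_\sigma>0$ is the inverse of twice the mass, and we put $\kappa_{\sigma\tau}=\kappa_\sigma+\kappa_\tau$ and $T_\sigma=-\kappa_\sigma\Delta+U_\sigma$. We denote by $E_{N,1}\le E_{N,2}\le\dots$ the eigenvalues of $H_N$, that is, the min-max values of its quadratic form.

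The scattering lengths $\fa_{\sigma\tau}$ and coupling constants $g_{\sigma\tau}$ are defined by
\begin{equation}\label{g}
g_{\sigma\tau}=4\pi\kappa_{\sigma\tau}\fa_{\sigma\tau}=\inf\Big\{\int_{\R^3}\kappa_{\sigma\tau}|\nabla f|^2+V_{\sigma\tau}f^2:\ 1-f\in\dot H^1(\R^3)\Big\}.
\end{equation}
To leading order, the energy per particle is the minimum $\eGP$ of the Gross--Pitaevskii (GP) functional
\begin{equation}
\cE[u]=\sum_\sigma c_\sigma\la u_\sigma,T_\sigma u_\sigma\ra+\frac12\sum_{\sigma,\tau}c_\sigma c_\tau g_{\sigma\tau}\int_{\R^3}|u_\sigma|^2|u_\tau|^2,\qquad\|u_\sigma\|_2=1 .
\end{equation}
Michelangeli, Nam and Olgiati \cite[Theorem 2.1]{MNO} proved that $E_{N,1}/N\to\eGP$, together with complete condensation. They treated two species of equal mass, with smooth compactly supported interactions obeying the miscibility condition $\fa_{11}\fa_{22}\ge\fa_{12}^2$. They reached the next order only in the mean-field scaling, and conjectured that Bogoliubov theory also holds for mixtures in the scaling \eqref{HN}.

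We prove this conjecture, and we remove the miscibility condition. In particular, we show that
\begin{equation}\label{intro}
E_{N,1}=N\eGP+\min_{\phi\in\cM}\eB(\phi)+o(1),
\end{equation}
where $\cM$ is the set of non-negative GP minimisers. The zero-point energy $\eB(\phi)$ is explicit and depends on the interactions only through their scattering lengths. We also find the limit of $E_{N,J}-N\eGP$ for every $J$.

For one species, the leading order goes back to \cite{LSY,LS}, and the second order to \cite{BBCS} on the torus and to \cite{NT,BSS} in a trap. In these works the minimiser is unique and non-degenerate. For a general mixture, $\cM$ is only known to be compact, and the Hessian of $\cE$ may have a kernel. We deal with this by localizing finitely many density averages on the scale $N^{-1/2}$. Such a localization is compatible with hard cores, and it permits us to add a small penalty that makes one minimiser unique and non-degenerate.

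\section{Main results}\label{sec:main}

Our assumptions on the potentials are the following.
\begin{itemize}
\item[$(A_1)$] $U_\sigma\in L^1_{\rm loc}(\R^3,\R)$ tends to $+\infty$ at infinity, and its negative part is in $L^p(\R^3)$ for some $p>3/2$.
\item[$(A_2)$] $V_{\sigma\tau}=V_{\tau\sigma}:\R^3\to[0,+\infty]$ is measurable and radial, and $R\int_{|x|>R}V_{\sigma\tau}\to0$ as $R\to\infty$.
\end{itemize}
Assumption $(A_2)$ includes hard spheres, and its decay condition is sharp (Remark \ref{rem:tail}). Compared with \cite{MNO}, $(A_1)$ allows stronger positive singularities of the trap but excludes the endpoint $p=3/2$ for negative ones. This makes the minimisers bounded.

Let $\phi\in\cM$ and $\rho_\sigma=\phi_\sigma^2$. The GP equations read
\begin{equation}\label{GPeq}
h_\sigma\phi_\sigma=0,\qquad h_\sigma=T_\sigma+U^{\rm mf}_\sigma-\lambda_\sigma,\qquad U^{\rm mf}_\sigma=\sum_\tau c_\tau g_{\sigma\tau}\rho_\tau ,
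\end{equation}
with Lagrange multipliers $\lambda_\sigma$. Put $P_\sigma=|\phi_\sigma\ra\la\phi_\sigma|$ and $Q_\sigma=1-P_\sigma$. On $\fh=L^2(\R^3,\mathbb C^S)$ let $Q=\bigoplus Q_\sigma$. On $\fh_+=Q\fh$ we consider
\[
h=\bigoplus_\sigma h_\sigma>0,\qquad B=Q\big(\sqrt{c_\sigma c_\tau}\,g_{\sigma\tau}\phi_\sigma\phi_\tau\big)_{\sigma,\tau}Q .
\]
The Hessian of $\cE$ in real directions is a multiple of $h+2B\ge0$. We define
\begin{equation}\label{Eks}
\begin{gathered}
E=\big(h^{1/2}(h+2B)h^{1/2}\big)^{1/2},\qquad X=1+2s=h^{-1/2}Eh^{-1/2},\\
k=\int_0^\infty e^{-th}Be^{-th}\,dt .
\end{gathered}
\end{equation}
The eigenvalues $0\le\varepsilon_1(\phi)\le\varepsilon_2(\phi)\le\dots$ of $E$ are the Bogoliubov excitation energies. We call $\phi$ \emph{degenerate} if $\varepsilon_1(\phi)=0$, that is, if $h+2B$ has a kernel.

The zero-point energy also contains a two-body correction. For a pair of species $(\sigma,\tau)$ we use the following objects on $L^2(\R^3_x\times\R^3_y)$:
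\[
\sh=h_\sigma\otimes1+1\otimes h_\tau,\quad \sQ=Q_\sigma\otimes Q_\tau,\quad\sP=1-\sQ,\quad G=\sh^{-1}\sQ,\quad\chi_0=\phi_\sigma\otimes\phi_\tau .
\]
With $\eta=\fa_{\sigma\tau}/|x-y|$, $\zeta=\sP\eta\chi_0$ and $r=2\nabla_x\eta\cdot(\kappa_\sigma\nabla_x-\kappa_\tau\nabla_y)\chi_0\in H^{-1}(\R^6)$, let
\begin{equation}\label{Dst}
\begin{split}
D_{\sigma\tau}={}&\la r,Gr\ra+\la\zeta,\sh\zeta\ra-2g_{\sigma\tau}\int(\chi_0\zeta)(x,x)\,dx\\
&+\frac{\kappa_{\sigma\tau}}2\iint\eta^2\,\nabla\rho_\sigma(x)\cdot\nabla\rho_\tau(y)\,dx\,dy .
\end{split}
\end{equation}
This is the finite part of the divergent expression $g_{\sigma\tau}^2\la\delta(x-y)\chi_0,G\,\delta(x-y)\chi_0\ra$; see Lemma \ref{lem:2body}. Finally,
\begin{equation}\label{eBog}
\begin{gathered}
\eB(\phi)=\Tr\big[(k+s)\,shs\big]+C_0,\\
C_0=-\frac12\sum_\sigma c_\sigma g_{\sigma\sigma}\int\rho_\sigma^2-\frac12\sum_{\sigma,\tau}c_\sigma c_\tau D_{\sigma\tau}.
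\end{gathered}
\end{equation}
Formally, the trace is the familiar expression $\frac12\Tr[E-h-B+Bk]$.

To each $\phi\in\cM$ and each finitely supported sequence $\mathbf n=(n_q)_{q\ge1}$ of non-negative integers we attach the \emph{level} $\eB(\phi)+\sum_qn_q\varepsilon_q(\phi)$. Let
\[
\Lambda_J=\inf\big\{\Lambda\in\R:\text{ at least $J$ pairs $(\phi,\mathbf n)$ have level}\le\Lambda\big\}.
\]
For degenerate $\phi$, the level $\eB(\phi)$ is thus counted infinitely many times. For $\mathbf k\in\mathbb N_0^S$, we write $\Gamma^{(\mathbf k)}_\Psi$ for the reduced density matrix of $\Psi$ with $k_\sigma$ particles of species $\sigma$, normalised to have trace one.

\begin{theorem}[Second order in the Gross--Pitaevskii limit]\label{thm:main}
Assume $(A_1)$ and $(A_2)$.
\begin{itemize}
\item[(i)] The set $\cM$ is non-empty and compact in $\fh$, and $\eB$ is finite and continuous on it.
\item[(ii)] For every $J\ge1$,
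\[
\lim_{N\to\infty}\big(E_{N,J}-N\eGP\big)=\Lambda_J .
\]
In particular, \eqref{intro} holds.
\item[(iii)] Let $\Psi_N$ be normalised with $\la\Psi_N,H_N\Psi_N\ra=E_{N,1}+o(1)$. Every subsequence has a further subsequence along which
\begin{equation}\label{deF}
\Gamma^{(\mathbf k)}_{\Psi_N}\to\int\bigotimes_\sigma|u_\sigma^{\otimes k_\sigma}\ra\la u_\sigma^{\otimes k_\sigma}|\,d\nu(u)\qquad\text{for all }\mathbf k
\end{equation}
in trace norm, where $\nu$ is a probability measure on $\{\phi\in\cM:\eB(\phi)=\Lambda_1\}$.
\end{itemize}
\end{theorem}

Several minimisers do occur. Take two species with identical parameters and let $g_{12}$ grow. The least energy with $\phi_1=\phi_2$ diverges, whereas a pair with disjoint supports has bounded energy. So for large $g_{12}$ the minimisers come in pairs, and $E_{N,2}-E_{N,1}\to0$.

In the miscible case we can describe the ground state more precisely. Let $\cN=\sum_iQ_i$ count the particles outside the condensates. Let $\cU_N$ be the excitation map of \cite{LNSS,MNO}, which removes the condensed particles and sends $\mathcal H_N$ isometrically into the Fock space over $\fh_+$. If $\phi$ is non-degenerate, let $\xi^s$ be the normalised quasi-free state annihilated by $a((1+s)u)+a^*(su)$ for all real $u\in\fh_+$.

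\begin{theorem}[Optimal condensation and norm approximation]\label{thm:misc}
Assume $(A_1)$ and $(A_2)$, and that $\cM$ consists of one non-degenerate point $\phi$. This holds whenever the matrix $(g_{\sigma\tau})$ is positive semi-definite.
\begin{itemize}
\item[(i)] There are $c,C>0$ such that $H_N\ge N\eGP+c\,\cN-C$.
\item[(ii)] If $\Psi_N$ is as in Theorem \ref{thm:main}(iii), then after a choice of phases
\[
\|(\cN+1)^{1/2}(\cU_N\Psi_N-\xi^s)\|\to0 .
\]
In particular, $\la\Psi_N,\cN\Psi_N\ra\to\Tr[s^2(1+2s)^{-1}]$.
\end{itemize}
\end{theorem}

For two species of equal mass, positive semi-definiteness is the miscibility condition of \cite{MNO}. The limit in (ii) is positive unless all $g_{\sigma\tau}$ vanish, so the rate in (i) is optimal. Our method gives no rate for the convergence in Theorem \ref{thm:main}(ii), and it does not cover attractive interactions.

We know of no earlier second order result for trapped mixtures in this scaling. Olivieri \cite{Ol} derived a Lee--Huang--Yang expansion for miscible binary mixtures with soft potentials in the thermodynamic limit. For one species, optimal condensation in a trap was proved in \cite{NNRT,BSS0}. On the torus, a second order upper bound for hard spheres is due to \cite{BCOPS}, and integrable potentials with tails $\int_{|x|>R}V=O(R^{-\gamma})$, $\gamma>1$, are treated in \cite{RT}. Several non-degenerate condensates were considered in the mean-field regime in \cite{NS}.

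The proof borrows several ideas. The completion of squares in Section \ref{sec:squares} is a variant of the method of Brooks \cite{Br} and Brennecke--Brooks--Caraci--Oldenburg \cite{BBCO}; see also \cite{NNRT}. Replacing a hard core by an integrable potential in a lower bound follows Fournais--Solovej \cite{FS}, and the localization in $\cN$ follows \cite{LNSS}. Jastrow factors were combined with Bogoliubov states in \cite{BCOPS,BBCOS}. Our treatment of degenerate minimisers is modelled on Melin's inequality \cite{Me} and on Deleporte's work on quantum selection in finite dimensions \cite{De}.

Theorems \ref{thm:main} and \ref{thm:misc} are proved in Sections \ref{sec:proof} and \ref{sec:misc}. Two lemmas on one- and two-body operators are proved in Appendix \ref{app}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Constants $C,c>0$ do not depend on $N$. We write $\la A\ra_\Psi=\la\Psi,A\Psi\ra$, in the sense of quadratic forms. The Schatten classes are denoted by $\fS^p$. Eigenfunctions of one-body operators are taken real.

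\subsection{GP minimisers}

Under $(A_1)$, $T_\sigma$ has compact resolvent and its form domain embeds in $H^1$. Moreover $e^{-tT_\sigma}$ is positivity improving, and $\|e^{-tT_\sigma}\|_{L^2\to L^\infty}\le Ct^{-3/4}$ for $t\le1$ \cite{Si}. By the direct method, $\cM$ is non-empty and compact. A non-negative normalised solution of \eqref{GPeq} is the simple, strictly positive ground state of $h_\sigma$. Since $U^{\rm mf}_\sigma\ge0$, the kernel of $e^{-th_\sigma}$ is dominated by that of $e^{t\lambda_\sigma}e^{-tT_\sigma}$. Hence all eigenfunctions of $h_\sigma$ are bounded, and
\begin{equation}\label{heat}
\|e^{-th}Q\|_{L^2\to L^\infty}\le Ct^{-3/4}e^{-ct}\qquad(t>0).
\end{equation}

We call $(\phi^N)$ a \emph{convergent sequence} if $\phi^N$ is a non-negative normalised solution of \eqref{GPeq} for traps $U^N$, with $\|U^N-U\|_\infty\to0$ and $\phi^N\to\phi\in\cM$ in $\fh$. The multipliers are then bounded, so $\phi^N$ is bounded in $L^\infty$ by the above. Write \eqref{GPeq} as $(T_\sigma+C)\phi^N_\sigma=(C+\lambda^N_\sigma+U_\sigma-U_\sigma^N-U^{{\rm mf},N}_\sigma)\phi^N_\sigma$. The right side converges in $L^2$. Hence $\phi^N\to\phi$ in $L^\infty$ and in the form domain, and $\|h^N_\sigma-h_\sigma\|\to0$.

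For $\phi\in\cM$ and any normalised $u$, \eqref{GPeq} gives
\begin{equation}\label{Taylor}
\cE[u]-\eGP=\sum_\sigma c_\sigma\la u_\sigma,h_\sigma u_\sigma\ra+\frac12\sum_{\sigma,\tau}c_\sigma c_\tau g_{\sigma\tau}\int(|u_\sigma|^2-\rho_\sigma)(|u_\tau|^2-\rho_\tau).
\end{equation}
Expanding to second order yields $h+2B\ge0$. If $u$ is any minimiser, then $\phi=(|u_\sigma|)_\sigma\in\cM$, and \eqref{Taylor} shows that $u_\sigma$ equals $\phi_\sigma$ up to a constant phase.

\begin{lemma}\label{lem:min}
Non-degenerate minimisers are isolated in $\cM$. Moreover, there are $n_0$ and functions $\gamma_\sigma\in C_c^\infty(\R^3,\R^{n_0})$ with the following properties.
\begin{itemize}
\item[(a)] The map $m(u)=\sum_\sigma c_\sigma\int\gamma_\sigma|u_\sigma|^2$ is injective on $\cM$.
\item[(b)] For each $\phi\in\cM$, no non-zero vector in $\ker(h+2B)$ is orthogonal to all the vectors $\tilde\gamma_\alpha=Q(\sqrt{c_\sigma}\gamma_{\sigma,\alpha}\phi_\sigma)_\sigma$, $\alpha\le n_0$.
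\end{itemize}
\end{lemma}

\begin{proof}
Let $\phi\ne\phi'$ be in $\cM$, and let $u$ be the unit vector proportional to $(\sqrt{c_\sigma}(\phi'_\sigma-\phi_\sigma))_\sigma$. Then $u_\sigma\perp\phi_\sigma+\phi'_\sigma$, and by \eqref{Taylor}
\[
\la u,hu\ra+\frac12\sum_{\sigma,\tau}\sqrt{c_\sigma c_\tau}\,g_{\sigma\tau}\int(\phi_\sigma+\phi'_\sigma)(\phi_\tau+\phi'_\tau)u_\sigma u_\tau=0 .
\]
So $u$ lies in a fixed compact set $\mathcal K$ of real unit vectors, defined by $\sum\la u_\sigma,T_\sigma u_\sigma\ra\le C$. If $\phi'\to\phi$, every limit point of $u$ belongs to $\ker(h+2B)$. This proves the first claim.

For $C$ large, $\mathcal K$ also contains the real unit vectors of all the kernels. The functions $(\sqrt{c_\sigma}(\phi_\sigma+\phi'_\sigma)u_\sigma)_\sigma$, with $\phi,\phi'\in\cM$ and $u\in\mathcal K$, form a compact subset of $L^1\setminus\{0\}$. Hence there are finitely many test functions such that none of these functions is orthogonal to all of them. This gives (a), and the case $\phi'=\phi$ gives (b).
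\end{proof}

We fix such $\gamma_\sigma$ and introduce the bounded collective variable
\[
Y=\frac1N\sum_i\gamma_i(x_i)\in\R^{n_0}.
\]
Since $\sum_i|\nabla_iY|^2\le C/N$, the IMS error of a fixed smooth partition of unity in $Y$ is $O(1/N)$.

\subsection{Reduction to bounded interactions}

We omit the species indices. For bounded, compactly supported $V$, the minimiser $f$ in \eqref{g} is the radial solution of $\kappa\Delta f=Vf$ with $f\to1$ at infinity. It satisfies $0\le f\le1$ and $\int Vf=g(V)$ \cite[Appendix C]{LSSY}.

Let $V^n=\min(V,n)\one(|x|\le n)$. By compactness and Fatou's lemma, $g(V^n)\uparrow g$ as $n\to\infty$. Likewise, for fixed $N$, the eigenvalues of \eqref{HN} with interactions $V^n$ increase to $E_{N,J}$. Choose $n=n_N\ge N^2$ so large that $g-g(V^n)\le N^{-2}$ and the first $N$ eigenvalues differ by at most $1/N$. Call the resulting Hamiltonian $H_N^+$.

Let $f^n$ be the scattering solution of $V^n$ and let $t=N^{-5/4}$. The potential $V^nf^n/(f^n+t)\le V^n$ has scattering solution $(f^n+t)/(1+t)$ and coupling constant $g(V^n)/(1+t)$. Its integral is at most $gN^{5/4}$. Call the corresponding Hamiltonian $H_N^-$. Then $H_N^-\le H_N^+\le H_N$. It suffices to bound the eigenvalues of $H_N^+$ from above and those of $H_N^-$ from below.

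For either choice, let $v$ be the rescaled pair potential in $H_N^\pm$ and $f=1-w$ its scattering solution. Put $\omega=Nvf$ and $\eta_N=Nw$. Then $-\kappa\Delta\eta_N=\omega\ge0$ and $\int\omega=g-o(1/N)\le g$. By Newton's theorem and \eqref{g},
\begin{equation}\label{w}
0\le w\le\min\Big(1,\frac{\fa}{N|x|}\Big),\qquad|\nabla w|\le\frac{\fa}{N|x|^2},\qquad\int\kappa|\nabla w|^2+vf^2\le\frac gN .
\end{equation}
By $(A_2)$,
\[
\int\min(1,|x|^2)\,\omega\le\frac2{N^2}\int_0^NR\min\Big(g,\int_{|z|>R}V\Big)\,dR=o(1/N).
\]
It follows that $\eta_N\to\fa/|x|$ and $\nabla\eta_N\to\nabla(\fa/|x|)$ pointwise away from $0$. It also follows that $|\widehat\omega(p)-g|\le\min(2g,o(1/N)(1+p^2))$. So, uniformly for $\rho,\rho'$ in bounded subsets of $H^1$,
\begin{equation}\label{omega}
\|\omega*\rho-g\rho\|_2=o(N^{-1/2}),\qquad\la\rho',\omega*\rho-g\rho\ra=o(1/N).
\end{equation}

\subsection{Dyson lemma and the leading order}

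\begin{proposition}\label{prop:lead}
Let $\Psi_N$ be normalised with $\la H_N^-\ra_{\Psi_N}\le CN$. Along a subsequence, there is a probability measure $\nu$ on $\{u:\|u_\sigma\|_2=1\text{ for all }\sigma\}$ such that \eqref{deF} holds, $Y$ converges in law to $m(u)$, and
\[
\liminf N^{-1}\la H_N^-\ra_{\Psi_N}\ge\int\cE[u]\,d\nu(u).
\]
\end{proposition}

\begin{proof}
We have $\|\nabla_i\Psi_N\|\le C$, and the one-body density matrices are relatively compact in trace norm. Identify $\mathcal H_N$ with the subspace of $\fh^{\otimes_{\rm sym}N}$ with $N_\sigma$ particles in the component $\sigma$. By the quantum de Finetti theorem \cite{LNR}, along a subsequence all reduced density matrices converge in trace norm to $\int|z^{\otimes n}\ra\la z^{\otimes n}|$, for a probability measure on the unit sphere of $\fh$. As $N_\sigma/N$ does not fluctuate, $\|z_\sigma\|^2=c_\sigma$ almost surely. Setting $z_\sigma=\sqrt{c_\sigma}u_\sigma$ gives \eqref{deF}. Consequently the empirical measures $N^{-1}\sum_{j\in\sigma}\delta_{x_j}$ converge jointly in law to $c_\sigma|u_\sigma|^2$.

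The trap energy is lower semicontinuous, since the negative part of $U_\sigma$ is bounded up to a function that is small in $L^{3/2}$. For the rest we split the kinetic energy in space, as in \cite{LS}. Let $R=\epsilon N^{-1/3}$ and let $U_R$ be the indicator function of $\{R/2\le|x|\le R\}$, normalised in $L^1$. Dyson's lemma \cite[Lemma 2.5]{LSSY} states that a radial potential $v'\ge0$ supported in $|x|\le R/2$ satisfies
\[
\int_{|x|\le R}\kappa_{\sigma\tau}|\nabla\psi|^2+v'|\psi|^2\ge g(v')\int U_R|\psi|^2 .
\]
We take $v'=v\one(|x|\le R/2)$, for which $g(v')\ge g(v)-\int_{|x|>R/2}v=(g-o(1))/N$.

Fix $i$. Call $j\ne i$ isolated if $|x_j-x_l|>2R$ for all $l\ne i,j$. Let $b$ be the number of non-isolated particles divided by $N$. Sobolev's inequality in $x_j$ gives $\la b\ra\le C(NR^3)^{2/3}=C\epsilon^2$. The balls of radius $R$ around the isolated particles are disjoint, and their union $\Omega$ has volume at most $C\epsilon^3$. Assign to particle $i$ the fraction $\kappa_i/\kappa_{ij}$ of $v_{ij}$, and put $\tilde g_{ij}=\kappa_ig_{ij}/\kappa_{ij}$. Then
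\[
\kappa_i\|\nabla_i\Psi_N\|^2+\sum_{j\ne i}\frac{\kappa_i}{\kappa_{ij}}\la v_{ij}\ra\ge\kappa_i\|\one(x_i\notin\Omega)\nabla_i\Psi_N\|^2+\la A(x_i)\ra-o(1),
\]
where $A(x)=N^{-1}\sum_{j\text{ isolated}}\tilde g_{ij}U_R(x-x_j)\le C\epsilon^{-3}$. If $P'$ is a finite rank projection with range in $C_c^\infty$, then
\[
\|\one(x_i\notin\Omega)\nabla_i\Psi_N\|\ge\|P'_i\nabla_i\Psi_N\|-C_{P'}\epsilon^{3/2}.
\]

Let $A'$ be defined like $A$, but with the sum over all $j\ne i$. Let $\beta_t$ be a smooth mollifier of range $t$, and let $L>0$. Since $\|\nabla_i|\Psi_N|^2\|_1\le C$, replacing $A$ by $A*\beta_t$ costs at most $C\epsilon^{-3}t$. The function $A''=\min(A'*\beta_t,L)-\min(A*\beta_t,L)$ satisfies $0\le A''\le L$ and $\|A''\|_1\le Cb$. In the variable $x_i$ we use $\int A''|\psi|^2\le C\|A''\|_3\|\psi\|_2\|\nabla\psi\|_2$. This gives $\la A''(x_i)\ra\le CL^{2/3}\la b^{2/3}\ra^{1/2}\le C(L\epsilon)^{2/3}$. Therefore
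\[
\la A(x_i)\ra\ge\la\min(A'*\beta_t,L)(x_i)\ra-C\epsilon^{-3}t-C(L\epsilon)^{2/3}.
\]
After averaging over $i$, the first term is, up to $o(1)$, the expectation of a bounded continuous function of the empirical measures. So the kinetic and interaction energy per particle is asymptotically at least
\[
\int d\nu(u)\sum_\sigma c_\sigma\Big[\kappa_\sigma\|P'\nabla u_\sigma\|^2+\int|u_\sigma|^2\min\Big(\sum_\tau\tilde g_{\sigma\tau}c_\tau|u_\tau|^2*\beta_t,L\Big)\Big],
\]
minus the three errors above. We let $t\to0$, $\epsilon\to0$, $L\to\infty$ and $P'\uparrow1$, in this order. Fatou's lemma and $\tilde g_{\sigma\tau}+\tilde g_{\tau\sigma}=g_{\sigma\tau}$ conclude the proof.
\end{proof}

\subsection{Bogoliubov Hamiltonian}

Fix $\phi\in\cM$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:ks}
The operators $k,s$ are real, symmetric and in $\fS^2$. Moreover $h^{1/2}s\in\fS^4$, $h(k-s)\in\fS^2$, $\ker X=\ker(h+2B)$, and
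\begin{equation}\label{Riccati}
hk+kh=B=hs+sh+2shs
\end{equation}
as forms. The trace $\Tr[(k+s)shs]=\Tr[(k+s)h(k-s)]$ is continuous in $\phi$.
\end{lemma}

Let $(\mu_n,e_n)$ be the eigenpairs of $h$ on $\fh_+$. For $M\ge K\ge1$, put
\[
h^<=\min(h,M),\qquad h^>=h-h^<,\qquad\cN_K=\dG(\one(h>K)).
\]
On the Fock space over $\fh_+$ we use $a_n=a(e_n)$, the fields $\Phi(u)=a(u)+a^*(u)$ for real $u$, and $\bY=\sum_\alpha\Phi(\tilde\gamma_\alpha)^2$. For real symmetric $\Theta\in\fS^2$ let $\cP(\Theta)=\sum\Theta_{mn}(a_m^*a_n^*+a_ma_n)$, so that $\pm\cP(\Theta)\le C\|\Theta\|_{\fS^2}(\cN+1)$.

For real symmetric $s'\in\fS^2$, define on $D(\cN^{1/2})$
\[
d(u)=a(u)+\Phi(s'u),\qquad\bD^{s'}_M=\sum_n\min(\mu_n,M)\,d^*(e_n)d(e_n),\qquad\bD^{s'}=\sup_M\bD^{s'}_M .
\]
We omit the superscript when $s'=s$. The Bogoliubov Hamiltonian is the quadratic form $\eB(\phi)+\bD$. For bounded real symmetric $A$, normal ordering gives
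\begin{equation}\label{normal}
\sum_{m,n}A_{mn}d^*(e_m)d(e_n)=\dG(A+\Theta)+\tfrac12\cP(\Theta)+\Tr[s'As'],
\end{equation}
where $\Theta=As'+s'A+2s'As'$.

Suppose that $X'=1+2s'\ge c>0$. Then the operators $b(u)=d(X'^{-1/2}u)$ satisfy the canonical commutation relations. Their creation part is Hilbert--Schmidt, so by Shale's theorem \cite{Sh} they are unitarily equivalent to the $a(u)$. The unitary preserves $D(\cN^{1/2})$. Let $\xi^{s'}$ be the vacuum of the $b(u)$. We have
\begin{equation}\label{diag}
\bD^{s'}_M=\dG_b(X'^{1/2}h^<X'^{1/2}),\qquad\Phi(u)=b(X'^{-1/2}u)+b^*(X'^{-1/2}u).
\end{equation}

Let $\mathcal C$ be the set of real $u\in\fh_+$ in the form domain of $h$ such that all $u_\sigma/\phi_\sigma$ are bounded. Functions bounded by a multiple of $\phi_\sigma$ are dense and are preserved by $e^{-th_\sigma}$. Hence $\mathcal C$ spans a form core of $h$.

\begin{lemma}\label{lem:Bog}
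\begin{itemize}
\item[(a)] $\cN_K\le2K^{-1}\bD_M+C\|s\one(h>K)\|_{\fS^2}^2(\cN+1)$.
\item[(b)] If $\epsilon>0$, or if $\epsilon=0$ and $\phi$ is non-degenerate, then $\cN\le C_\epsilon(\bD_1+\epsilon\bY+1)$.
\item[(c)] If $\phi$ is non-degenerate, then $\bD$ is unitarily equivalent to $\dG(E)$, and the min-max values of $\bD_M$ converge to those of $\bD$ as $M\to\infty$. If $\phi$ is degenerate, all min-max values of $\bD$ vanish.
\item[(d)] Let $1+2s'\ge c>0$ and $h^{1/2}(s-s')\in\fS^2$. Then the vectors $p(\Phi(u_1),\dots,\Phi(u_n))\xi^{s'}$, with $p$ a polynomial and $u_\alpha\in\mathcal C$, form a core for the form $\bD+\cN+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $a_n=d(e_n)-\Phi(se_n)$.

(b) By \eqref{normal} with $A=1$, the operator $\sum d^*(e_n)d(e_n)+\epsilon\bY$ equals $\dG(1+\Theta)+\frac12\cP(\Theta)$ plus a constant. Here $\Theta\in\fS^2$ and $1+2\Theta=X^2+4\epsilon\sum|\tilde\gamma_\alpha\ra\la\tilde\gamma_\alpha|$. This operator has no kernel, by Lemma \ref{lem:min}(b) or by non-degeneracy. So $1+2\Theta\ge c$ for some $c\in(0,1)$. Diagonalise $\Theta$, and in each mode use
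\[
(\beta+\theta)a^*a+\tfrac\theta2(a^2+a^{*2})\ge\tfrac12\big(\sqrt{\beta(\beta+2\theta)}-\beta-\theta\big)\ge-\theta^2/\beta
\]
with $\beta=1-c$. This gives the lower bound $c\cN-C$.

(c) In the non-degenerate case apply \eqref{diag} with $s'=s$. The operator $X^{1/2}hX^{1/2}$ has the same eigenvalues as $h^{1/2}Xh^{1/2}=E$. The inverse of $X^{1/2}h^<X^{1/2}$ converges in norm to its inverse.

In the degenerate case, let $P_0$ be the finite rank projection onto $\ker X\subset D(h)$, and take $s'=s+\delta P_0/2$. Fix a real unit vector $u\in\ker X$. On the span of $b^*(u)^n\xi^{s'}$, $n<J$, formula \eqref{diag} gives $\bD^{s'}\le CJ\delta$. It also gives $\Phi(u')^2\le CJ/\delta$ there, for all real unit $u'\in\ker X$. Hence
\[
\bD\le2\bD^{s'}+\frac{\delta^2}2\sum_n\mu_n\Phi(P_0e_n)^2\le CJ\delta
\]
on this $J$-dimensional space. Let $\delta\to0$.

(d) The forms $\bD+\cN+1$ and $\bD^{s'}+1$ are equivalent. By \eqref{diag}, the given vectors span the algebraic $b$-Fock space over $X'^{-1/2}\mathcal C$. This set spans a form core of $X'^{1/2}hX'^{1/2}$.
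\end{proof}

\subsection{Estimate in the excitation Fock space}\label{sec:squares}

Let $\phi^N\to\phi$ be a convergent sequence. In this subsection $H_N^\pm$ and $\cE$ contain the traps $U^N$, and many-body operators are built from $\phi^N$. We identify them with their images under $\cU_N$. This map replaces $a^*(\phi^N_\sigma)a(\phi^N_\sigma)$ by $N_\sigma-\cN_\sigma$, and $a^*(u)a(\phi^N_\sigma)$ by $a^*(u)\sqrt{N_\sigma-\cN_\sigma}$ for $u\perp\phi^N_\sigma$ \cite[Section 4.3]{MNO}. Here $\cN_\sigma$ counts the excitations of species $\sigma$. To work in a fixed Fock space, we compose $\cU_N$ with the second quantization of the rotations sending $\phi^N_\sigma$ to $\phi_\sigma$. These rotations tend to the identity in norm.

Let $z_\sigma$ be real and bounded with $\int z_\sigma\rho_\sigma=0$, and put $u_\sigma=\sqrt{c_\sigma}z_\sigma\phi_\sigma$. Then
\begin{equation}\label{Z}
Z(u):=\frac1{\sqrt N}\sum_iz_i(x_i)=\sum_\sigma\Big(a^*(u_\sigma)\sqrt{1-\frac{\cN_\sigma}{N_\sigma}}+{\rm h.c.}\Big)+\frac{\dG(QzQ)}{\sqrt N}.
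\end{equation}
In particular,
\begin{equation}\label{pen}
\pm\big(N|Y-m(\phi^N)|^2-\bY\big)\le o(1)(\cN+1)+CN^{-1/2}(\cN+1)^{3/2}.
\end{equation}

From now on $K$ is not an eigenvalue of the limiting $h$. For each pair of species define the finite rank operators
\[
\Pi=\sP\,\one(\sh\le K),\qquad W=G\omega\Pi,\qquad D=\Pi(\omega G\omega-\omega\eta_N)\Pi ,
\]
where $\omega$ and $\eta_N$ act by multiplication as functions of $x-y$. The range of $\Pi$ has a basis of products $\chi=e\otimes e'$ of eigenfunctions, with at least one factor in the condensate. The next lemma is also proved in Appendix \ref{app}.

\begin{lemma}\label{lem:2body}
\begin{itemize}
\item[(a)] $\|W\|+\|D\|\le C_K$. If $W\chi$ is regarded as the kernel of a one-body operator, then $\|(h^>)^{1/2}(W\chi)\|\le C_KM^{-1/2}$.
\item[(b)] The kernel $(\sqrt{c_\sigma c_\tau}\,W\chi_0)_{\sigma,\tau}$ converges to $k$ in $\fS^2$, and $\la\chi_0,D\chi_0\ra\to D_{\sigma\tau}$. The limit $D_{\sigma\tau}$ is finite and continuous in $\phi$.
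\item[(c)] Let $\phi^N=\phi$, and let $\beta\in C_c^\infty(\R^3)$ equal $1$ near $0$. Then $W\chi-\sQ\beta\eta_N\chi$ converges in the form domain of $\sh$.
\end{itemize}
\end{lemma}

Lemmas \ref{lem:ks} and \ref{lem:2body} complete the proof of Theorem \ref{thm:main}(i). We now introduce two non-negative forms,
\begin{align*}
\la\cS_1\ra_\Psi&=\sum_i\Big\|(h_i^>)^{1/2}\Big(\Psi+\frac1N\sum_{j\ne i}W_{ij}\Psi\Big)\Big\|^2,\\
\la\cS_2\ra_\Psi&=\sum_{i<j}\big\|v_{ij}^{1/2}(\Psi-f_{ij}\Pi_{ij}\Psi)\big\|^2 .
\end{align*}
The symbol $\delta$ will denote any quantity with $\lim_{M\to\infty}\limsup_{N\to\infty}\delta=0$ for each $K$.

\begin{proposition}\label{prop:key}
With $C$ independent of $K$ and $M$,
\begin{multline}\label{key}
\pm\big(H_N^{\#}-N\cE[\phi^N]-\eB(\phi)-\bD_M-\cS_1-\cS_2\big)\\
\le C\cN_K+\delta(\cN+1)+C_{K,M}N^{-1/2}(\cN+1)^{3/2},
\end{multline}
where $H_N^{\#}$ is either $H_N^+$ or $H_N^-$.
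\end{proposition}

\begin{proof}
A term is called negligible if it is bounded by the right side of \eqref{key}. We use the following observation several times. If $A_n$ is a bounded sequence of self-adjoint operators tending strongly to $0$, then $\pm A_n\le C\one(h>K)+o(1)$, because $\one(h\le K)$ has finite rank.

\medskip\noindent\textbf{Completion of the squares.}
Let $\sh^{<}=h^{<}\otimes1+1\otimes h^{<}$ and $\sh^>=\sh-\sh^<$. Expanding the squares gives
\begin{align*}
\cS_1&=\sum_ih_i^>+\frac1N\sum_{i<j}\Big(\sh^>W+W^*\sh^>+\frac1NW^*\sh^>W\Big)_{ij}+\mathcal R,\\
\cS_2&=\sum_{i<j}v_{ij}-\frac1N\sum_{i<j}\big(\omega\Pi+\Pi\omega-\Pi\omega f\Pi\big)_{ij},
\end{align*}
where $\mathcal R=N^{-2}\sum W_{ij}^*h_i^>W_{il}$, the sum running over distinct $i,j,l$. We insert $\omega\Pi=\sP\omega\Pi+\sh W$, $f=1-\eta_N/N$ and $W^*\sh W=\Pi\omega G\omega\Pi$. The result is the identity
\begin{equation}\label{ident}
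\begin{split}
H_N^{\#}={}&\cS_1+\cS_2-\mathcal R-\frac1N\sum_{i<j}\big((\sP-\Pi)\omega(\sP-\Pi)\big)_{ij}\\
&+\sum_i\big(h_i^<+\lambda_i-U_i^{\rm mf}\big)+\frac1N\sum_{i<j}A_{ij},
\end{split}
\end{equation}
with
\[
A=\sP\omega\sP+\sh^<W+W^*\sh^<+N^{-1}(W^*\sh^<W-D).
\]
Since $\phi^N$ is bounded and $\int\omega\le g$, we have $\|\sP\omega\sP\|\le C$. Also $\sP-\Pi\le\one(h>K)\otimes1+1\otimes\one(h>K)$. So the last term in the first line of \eqref{ident} is negligible.

To bound $\mathcal R$, write $W=\sum_\chi|W\chi\ra\la\chi|$. Let $A_\chi=A_\chi Q$ be the real one-body operator $(h^>)^{1/2}(W\chi)$. Let $\alpha(x_l,\cdot)$ be the partial scalar product of $\Psi$ with $\chi(x_i,x_j)$, and $\alpha'(x_j,\cdot)$ the one with $\chi'(x_i,x_l)$. Then $\la W_{ij}\Psi,h_i^>W_{il}\Psi\ra$ is a finite sum of terms
\[
\int A_\chi(x_i,x_j)\,\overline{\alpha(x_l,\cdot)}\,A_{\chi'}(x_i,x_l)\,\alpha'(x_j,\cdot)=\la A_{\chi'}\alpha,A_\chi\alpha'\ra .
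\]
By Lemma \ref{lem:2body}(a), each is at most $C_KM^{-1}\|Q_l\Psi\|\|Q_j\Psi\|$ in modulus. Summing gives $\pm\mathcal R\le C_KM^{-1}\cN$.

\medskip\noindent\textbf{The mean-field part.}
The second line of \eqref{ident} is a mean-field Hamiltonian, with $\|A\|\le C_{K,M}$. We insert $1=P+Q$ in each variable and sort the terms by the number of factors $Q$. Those with three or four factors are negligible. Those with none are
\begin{multline*}
\sum_\sigma N_\sigma\lambda_\sigma-\sum_\sigma(N_\sigma-\cN_\sigma)\int U^{\rm mf}_\sigma\rho_\sigma\\
+\frac1{2N}\sum_{\sigma,\tau}(N_\sigma-\cN_\sigma)(N_\tau-\cN_\tau-\delta_{\sigma\tau})\la\chi_0,A\chi_0\ra .
\end{multline*}
By \eqref{omega} and Lemma \ref{lem:2body}(b),
\[
\la\chi_0,A\chi_0\ra=g_{\sigma\tau}\int\rho_\sigma\rho_\tau+N^{-1}\big(\la W\chi_0,\sh^<W\chi_0\ra-D_{\sigma\tau}\big)+o(1/N).
\]
The terms linear in $\cN_\sigma$ cancel to leading order. Up to negligible terms we are left with $N\cE[\phi^N]+C_0+\Tr[kh^<k]$.

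The terms with one $Q$ are, up to negligible ones, $\sum_\sigma a^*(u_\sigma)\sqrt{N_\sigma-\cN_\sigma}+{\rm h.c.}$, with $u_\sigma=Q_\sigma\phi_\sigma(\sum_\tau c_\tau\omega*\rho_\tau-U_\sigma^{\rm mf})$. They are negligible, since $\|u_\sigma\|=o(N^{-1/2})$ by \eqref{omega}.

In the terms with two $Q$'s, replacing $N_\sigma-\cN_\sigma$ by $N_\sigma$ costs $C_{K,M}(\cN+1)^2/N$. Then $\sP\omega\sP$ yields a direct term $\dG(Q(\sum_\tau c_\tau\omega*\rho_\tau)Q)$, which cancels $-\dG(QU^{\rm mf}Q)$ up to a negligible term. It also yields an exchange term $\dG(B_N)$, where $B_N$ is the compression to $\fh_+$ of the kernel $\sqrt{c_\sigma c_\tau}\phi_\sigma(x)\omega(x-y)\phi_\tau(y)$. The operators $B_N$ are bounded and tend strongly to $B$. Finally, $\sh^<W+W^*\sh^<$ yields a pairing term, whose limit is given by Lemma \ref{lem:2body}(b). Altogether, up to negligible terms, the second line of \eqref{ident} is
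\begin{equation}\label{quad}
N\cE[\phi^N]+C_0+\Tr[kh^<k]+\dG(h^<+B)+\tfrac12\cP(B^M),\qquad B^M=h^<k+kh^< .
\end{equation}

\medskip\noindent\textbf{Comparison with $\bD_M$.}
Apply \eqref{normal} with $A=h^<$, and let $M\to\infty$. By Lemma \ref{lem:ks},
\[
\Theta-B^M=h^<(s-k)+(s-k)h^<+2sh^<s\to0\quad\text{in }\fS^2,
\]
and $\Tr[kh^<k-sh^<s]\to\Tr[(k+s)shs]$. The operators $B^M$ are uniformly bounded. Indeed, their compression to $\{h\le M\}$ equals that of $B$, and $\|\one(h>M)k\|\le\|B\|/M$. Their matrix elements show that $B^M\to B$ strongly. Hence \eqref{quad} equals $N\cE[\phi^N]+\eB(\phi)+\bD_M$ up to negligible terms.
\end{proof}

\subsection{Energy upper bound}

Fix $\phi\in\cM$ and take $\phi^N=\phi$. Let $\beta_\ell=\beta(\cdot/\ell)$, where $0\le\beta\le1$ is smooth and radial, equals $1$ for $|x|\le1/2$ and vanishes for $|x|\ge1$. Let $k_\ell$ be the compression to $\fh_+$ of the kernel $\sqrt{c_\sigma c_\tau}\,\beta_\ell\eta\chi_0$. Then $\|k_\ell\|_{\fS^2}\le C\sqrt\ell$, and $h^{1/2}(k-k_\ell)\in\fS^2$ by Lemma \ref{lem:2body}. So for small $\ell$, Lemma \ref{lem:Bog}(d) applies with $s'=k_\ell$.

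\begin{proposition}\label{prop:up}
Fix $\ell>0$ small enough, and let $\xi=p(\Phi(u_1),\dots,\Phi(u_n))\xi^{k_\ell}$ with $u_\alpha\in\mathcal C$. There are $\Psi_N\in\mathcal H_N$, depending linearly on $p$, such that $\|(\cN+1)(\cU_N\Psi_N-\xi)\|\to0$ and
\[
\limsup_{N\to\infty}\la H_N^+-N\eGP\ra_{\Psi_N}\le\la\eB(\phi)+\bD\ra_\xi .
\]
\end{proposition}

\begin{proof}
We divide all wave functions by $\prod_i\phi_i(x_i)$. The $x_i$ become independent random variables with bounded densities $\rho_i$, and $P_i$ is the expectation over $x_i$. The form of $h_i$ becomes $\kappa_i\|\nabla_i\psi\|^2$. For bounded functions this follows by testing \eqref{GPeq} with $|\psi|^2\phi$, and it extends by density. We write $(P_jg)$, in parentheses, when $P_j$ acts on the function $g$ only.

\medskip\noindent\textbf{Trial function.}
Let $\tw_{ij}=(\beta_\ell w)(x_i-x_j)$ and $\bar w_{ij}=(Q_iQ_j\tw_{ij})$. By \eqref{w}, with norms taken on $\R^3$,
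\begin{equation}\label{tw}
\begin{gathered}
\|\tw\|_1+\|\nabla\tw\|_1+\sup|\tw_{ij}-\bar w_{ij}|\le C/N,\\
\|\tw\|_2\le C\sqrt\ell/N,\qquad\|\tw\|_4^4\le CN^{-3},\qquad\|\nabla\tw\|_2^2\le C/N .
\end{gathered}
\end{equation}
With $Z=(Z(u_1),\dots,Z(u_n))$ as in \eqref{Z}, we set
\[
\psi=F\,p(Z),\qquad F=\prod_{i<j}F_{ij},\qquad F_{ij}=(1-\tw_{ij})\,e^{\tw_{ij}-\bar w_{ij}} .
\]
Note that $0\le F_{ij}\le e^{-\bar w_{ij}}\le e^{C/N}$. For a set $I$ of particles, let $F^I$ and $Z^I$ be obtained by deleting all factors and summands that involve $I$. Put
\[
\Xi^I=F^I(1+|Z^I|)^{\deg p},\qquad L_i^I=\sum_{n\notin I}\bar w_{in}\quad(i\in I).
\]

\medskip\noindent\textbf{Norm estimates.}
As a function of $x_i$, $L_i^I$ is a sum of independent centred random vectors in $L^2(\rho_i)$, each of norm at most $C\sqrt\ell/N$. By the bounded differences inequality,
\begin{equation}\label{gauss}
\mathbb P\big(\sqrt N\|L_i^I\|_{L^2(\rho_i)}>t\big)\le2e^{-t^2/(C\ell)} .
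\end{equation}
We claim that $\bE F^{12}\le C$ for small $\ell$, and we use the decoupling argument of \cite{dG}. If $I$ is a uniformly random subset, then $\sum_{i<j}\bar w_{ij}$ is the average of $2\sum_{i\in I}L_i^I$. By Jensen's inequality it suffices to bound $\bE\exp(-24\sum_{i\in I}L_i^I)$ for each $I$. Since $L_i^I\ge-C$ and $(P_iL_i^I)=0$, the integral over $x_i$, $i\in I$, is at most $\exp(C\sum_{i\in I}\|L_i^I\|^2_{L^2(\rho_i)})$. This norm depends only on the species of $i$, so \eqref{gauss} proves the claim. The same bound holds for each $F^I$. All moments of $Z^I$ are bounded, so $\|\Xi^I\|_{L^6}\le C$.

From now on $|I|\le3$. Write $\prod_{n\notin I}F_{in}=1+q_i$ and $F_{ij}=1+q_{ij}$. Since $1-t^2\le(1-t)e^t\le1$ on $[0,1]$,
\begin{equation}\label{q}
|q_i|\le C\min\Big(1,|L_i^I|+\sum_{n\notin I}\tw_{in}^2\Big),\qquad|q_{ij}|\le C(\tw_{ij}+N^{-1}).
\end{equation}
In particular $\|q_i\|_{L^2(\rho_i)}\le C\|L_i^I\|_{L^2(\rho_i)}+CN^{-1/2}$.

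Expand $\psi$ as a polynomial in $q_i$, $q_{ij}$ and $N^{-1/2}z_\alpha(x_i)$, with $i,j\in I$. The coefficients do not depend on the variables in $I$ and are bounded by $C\Xi^I$. The projection $\prod_{i\in I}Q_i$ annihilates every monomial that misses a variable in $I$. In the others, each one-variable factor has $L^2$ norm of order $N^{-1/2}$, by \eqref{gauss}. Each $q_{ij}$ has $L^2(\rho_i)$ norm at most $C/N$, uniformly in $x_j$. All factors are bounded. H\"older's inequality therefore gives $\|\prod_{i\in I}Q_i\psi\|\le CN^{-|I|/2}$, and so
\begin{equation}\label{N3}
\la\cN^3\ra_\psi\le C .
\end{equation}

Let $\psi_{ij}$ be $\psi$ without the factor $1-\tw_{ij}$, and put
\[
\Delta_{ij}=\psi_{ij}-\sP_{ij}\psi=\sQ_{ij}\psi_{ij}+\sP_{ij}(\tw_{ij}\psi_{ij}).
\]
The same expansion, with $I=\{i,j\}$, gives the pointwise bounds
\[
|\psi_{ij}|\le C\Xi^I,\qquad|\Delta_{ij}|\le C\,\Xi^I\,\Upsilon_i\Upsilon_j,\qquad\Upsilon_i:=|q_i|+(P_i|q_i|)+N^{-1/2}.
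\]
Conditionally on $x_i$, \eqref{tw} shows that $\bE(L_i^I)^4$ and $\bE(\sum_n\tw_{in}^2)^2$ are at most $CN^{-2}$. By \eqref{q}, the conditional $L^6$ norm of $\Upsilon_i$ is then at most $CN^{-1/3}$. If we also condition on a third variable $x_l$, this bound becomes $C(N^{-1/3}+\tw_{il})$, while $\Xi^I\le C\Xi^{I\cup\{l\}}$. By H\"older's inequality,
\begin{equation}\label{Delta}
\begin{aligned}
\bE\big[|\Delta_{ij}|^2\,\big|\,x_i,x_j\big]&\le CN^{-4/3},\\
\bE\big[|\Delta_{ij}|^2\,\big|\,x_i,x_j,x_l\big]&\le C(N^{-2/3}+\tw_{il}^2)(N^{-2/3}+\tw_{jl}^2).
\end{aligned}
\end{equation}

\medskip\noindent\textbf{Limit of the trial function.}
Realise the Fock space as a Gaussian $L^2$ space, in which the $\Phi_n=\Phi(e_n)$ are independent standard normal variables and $a_n=\partial/\partial\Phi_n$. Then $\xi^{k_\ell}$ is proportional to $e^{-\mathcal G}$, where $\mathcal G=\frac12\sum(k_\ell)_{mn}(\Phi_m\Phi_n-\delta_{mn})$.

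With probability tending to one, all distances $|x_i-x_j|$ exceed $N^{-3/4}$. On this event,
\[
\log F=-\sum_{i<j}\bar w_{ij}-\big(\tfrac12+o(1)\big)\sum_{i<j}\tw_{ij}^2 .
\]
The kernels $N\tw$ converge in $L^2$. So the second sum converges in probability to a constant, by the law of large numbers. In the first sum the terms are orthogonal, and we may replace $N\bar w$ by a fixed kernel of finite rank with a small $L^2$ error. By the central limit theorem, this sum converges in law to $\mathcal G$, jointly with $Z(u)\to\Phi(u)$ for finitely many $u\in\mathcal C$. After dividing $F$ by a fixed constant, $(F,Z)$ thus converges in law to $(\xi^{k_\ell},\Phi)$.

By uniform integrability, $\|\psi\|\to\|\xi\|$ and $\la p'(Z),\psi\ra\to\la p'(\Phi),\xi\ra$ for every polynomial $p'$ in finitely many such variables. By \eqref{Z}, $\cU_Np'(Z)\to p'(\Phi)$, and these vectors are dense. Hence $\cU_N\psi\to\xi$. By \eqref{N3}, the convergence holds in the graph norm of $\cN$.

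\medskip\noindent\textbf{Energy estimates.}
We will show that
\begin{equation}\label{Ssmall}
\la\cS_1+\cS_2\ra_\psi\le C\la\cN_K(\cN+1)\ra_\psi+\delta .
\end{equation}
Given this, we apply Proposition \ref{prop:key} and let $N\to\infty$, $M\to\infty$ and $K\to\infty$, in this order. Since $\la\cN_K(\cN+1)\ra_\xi\to0$, the proposition follows.

For $\cS_2$, write
\[
\psi-f_{ij}\Pi_{ij}\psi=(w_{ij}-\tw_{ij})\psi_{ij}+f_{ij}\Delta_{ij}+f_{ij}(\sP-\Pi)_{ij}\psi .
\]
By \eqref{w} and \eqref{Delta}, the three terms contribute at most $C\int_{|x|>\ell/2}v=o(1)$, $CN^{-1/3}$ and $C\la\cN_K\ra_\psi$, respectively.

For $\cS_1$ we need an elementary inequality. Let $A_{ij}$ be two-body operators with $A_{ij}=Q_jA_{ij}=A_{ij}\Pi'_{ij}$, where the projections $\Pi'_{ij}$ commute with $\cN$. For $j\ne l$ we have $\la A_{ij}\psi,A_{il}\psi\ra=\la A_{ij}Q_l\psi,A_{il}Q_j\psi\ra$. Therefore
\begin{equation}\label{sum}
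\sum_i\Big\|\sum_{j\ne i}A_{ij}\psi\Big\|^2\le\max\|A_{ij}\|^2\sum_{i\ne j}\la\Pi'_{ij}(\cN+1)\ra_\psi .
\end{equation}
Decompose $\psi+N^{-1}\sum_{j\ne i}W_{ij}\psi=\psi^{(1)}_i-\psi^{(2)}_i+\psi^{(3)}_i+\psi^{(4)}_i$, where
\begin{gather*}
\psi^{(1)}_i=\sum_{j\ne i}(N^{-1}W-\sQ\tw\Pi)_{ij}\psi,\qquad\psi^{(2)}_i=\sum_{j\ne i}P_j\bar w_{ij}P_i\psi,\\
\psi^{(3)}_i=N^{-1/2}\sum_\alpha z_\alpha(x_i)\,F^{\{i\}}\,(\partial_\alpha p)(Z^{\{i\}}),
\end{gather*}
and $\psi^{(4)}_i$ is the remainder.

For the first three terms, $\sum_i\|(h_i^>)^{1/2}\psi_i^{(n)}\|^2\le\delta$. Indeed, Lemma \ref{lem:2body}(c) gives $\|(h_i^>)^{1/2}(N^{-1}W-\sQ\tw\Pi)_{ij}\|\le\delta/N$, and we apply \eqref{sum} with $\Pi'=1$. By Lemma \ref{lem:2body}(a) and (c), the one-body operator with kernel $\bar w$ satisfies $\|(h^>)^{1/2}\bar w\|\le\delta/N$. Hence $\|(h_i^>)^{1/2}\psi^{(2)}_i\|\le\delta N^{-1}\sum_j\|Q_j\psi\|\le\delta N^{-1/2}$. For the third term we use that $(h^>)^{1/2}u_\alpha\to0$ as $M\to\infty$.

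For the remainder we use $h^>\le h$ and estimate the gradient. We have
\[
\nabla_i\psi=F\nabla_ip(Z)-\sum_{j\ne i}\nabla\tw_{ij}\,\psi_{ij}+\sum_{j\ne i}(P_j\nabla\tw_{ij})\psi .
\]
Together with $\nabla_iQ_i=\nabla_i$, $\sP_{ij}=P_j+Q_jP_i$ and $\nabla_iP_j\bar w_{ij}P_i=P_j\nabla\tw_{ij}Q_jP_i$, this gives
\begin{align*}
\nabla_i\psi^{(4)}_i={}&\big[F\nabla_ip(Z)-\nabla_i\psi^{(3)}_i\big]+\sum_{j\ne i}(P_j\nabla\tw_{ij})Q_j\psi+\sum_{j\ne i}Q_j\tw_{ij}\nabla_i\Pi_{ij}\psi\\
&-\sum_{j\ne i}Q_j\nabla\tw_{ij}(\sP-\Pi)_{ij}\psi-\sum_{j\ne i}\nabla\tw_{ij}\Delta_{ij}.
\end{align*}
We bound the squared norms of these five terms, summed over $i$.
\begin{enumerate}
\item The first term is at most $CN^{-1/2}\sum_\alpha|\nabla z_\alpha(x_i)|\,\Xi^{\{i\}}\Upsilon_i$ pointwise. It contributes $O(N^{-2/3})$.
\item The function $(P_j\nabla\tw_{ij})$ is $O(1/N)$ and depends only on $x_i$ and the species of $j$. So the second term contributes at most $CN^{-1}\|\cN\psi\|^2$.
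\item We have $\nabla_i\Pi_{ij}=\nabla_i\Pi_{ij}Q_iP_j$ and $\|\tw_{ij}\nabla_i\Pi_{ij}\|\le C_K/N$. By \eqref{sum} with $\Pi'_{ij}=Q_i$, the third term contributes at most $C_K/N$.
\item Since $\|\nabla\tw\,\sP\|^2\le C/N$, \eqref{sum} with $\Pi'=\sP-\Pi$ bounds the contribution of the fourth term by $C\la\cN_K(\cN+1)\ra_\psi$.
\item The fifth term contributes at most
\[
\sum_{i\ne j}\bE\,|\nabla\tw_{ij}|^2|\Delta_{ij}|^2+\sum_{i,j,l\text{ distinct}}\bE\,|\nabla\tw_{ij}||\nabla\tw_{il}||\Delta_{ij}|^2 .
\]
By \eqref{Delta}, the first sum is $O(N^{-1/3})$. In the second we insert \eqref{Delta} and integrate over $x_j$ and then over $x_l$. Each integration gives at most $C(N^{-2/3}\|\nabla\tw\|_1+\|\nabla\tw\|_2\|\tw\|_4^2)\le CN^{-5/3}$. So this sum is $O(N^{-1/3})$ too.
\end{enumerate}
This proves \eqref{Ssmall}.
\end{proof}

\subsection{Localization in Fock space}

Fix smooth functions $\theta_1,\theta_2\ge0$ with $\theta_1^2+\theta_2^2=1$, $\theta_1=1$ on $(-\infty,1]$ and $\theta_1=0$ on $[2,\infty)$. Given $\delta_0>0$, we write $\Psi^{(\alpha)}=\theta_\alpha(\cN/\delta_0N)\Psi$ for $\alpha=1,2$.

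\begin{proposition}\label{prop:low}
Let $\phi\in\cM$, $y_N\to m(\phi)$ and $0<\vartheta<1/2$. Consider one of the following two cases.
\begin{itemize}
\item[(a)] $\epsilon>0$.
\item[(b)] $\epsilon=0$, $\phi$ is non-degenerate, and we only consider states that vanish unless $Y\in\mathcal O$. Here $\mathcal O$ is a fixed closed ball with $\mathcal O\cap m(\cM)=\{m(\phi)\}$.
\end{itemize}
Then for every sufficiently large $M$ there are $\delta_0,c>0$ with the following property. For large $N$, all normalised $\Psi$ with $\la H_N^-\ra_\Psi\le N(\eGP+1)$ satisfy
\begin{equation}\label{low}
\big\la H_N^-+\epsilon N|Y-y_N|^2\big\ra_\Psi\ge N\eGP+\eB(\phi)-\vartheta+(1-\vartheta)\la\bD_M\ra_{\Psi^{(1)}}+cN\|\Psi^{(2)}\|^2 .
\end{equation}
Here $\cN$ and $\cU_N$ refer to a convergent sequence $\phi^N\to\phi$, with $\phi^N=\phi$ in case (b).
\end{proposition}

\begin{proof}
Put $\widetilde H=H_N^-+\epsilon N|Y-y_N|^2$. In case (a), let $\phi^N$ be a non-negative minimiser of $\cE+\epsilon|m-y_N|^2$. Since $m$ is injective on $\cM$, we have $\phi^N\to\phi$. Moreover $\phi^N$ solves \eqref{GPeq} with the traps $U^N_\sigma=U_\sigma+t_N\cdot\gamma_\sigma$, where $t_N=2\epsilon(m(\phi^N)-y_N)\to0$. So it is a convergent sequence.

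\medskip\noindent\textbf{Few excitations.}
We have
\[
\widetilde H\ge H_N^-+Nt_N\cdot(Y-m(\phi^N))+\epsilon N|Y-m(\phi^N)|^2 .
\]
The second term changes the traps to $U^N$. We apply Proposition \ref{prop:key} and \eqref{pen}, drop $\cS_1+\cS_2\ge0$, and use $\cE[\phi^N]\ge\eGP$. On the subspace $\cN\le2\delta_0N$, the errors are at most $C\cN_K+(\delta+C_{K,M}\sqrt{\delta_0})(\cN+1)$. We choose $K$ large, then $M$ large, then $\delta_0$ small. By Lemma \ref{lem:Bog}(a) and (b), for large $N$,
\begin{equation}\label{few}
\la\widetilde H-N\eGP\ra_{\Psi^{(1)}}\ge\big\la\eB(\phi)-\tfrac\vartheta2+(1-\tfrac\vartheta2)(\bD_M+\epsilon\bY)\big\ra_{\Psi^{(1)}} .
\end{equation}

\medskip\noindent\textbf{Many excitations.}
In case (a), $\widetilde H\ge N(\eGP+c)$ on the subspace $\cN\ge\delta_0N$, for some $c>0$ and large $N$. Otherwise Proposition \ref{prop:lead} would give a sequence in this subspace whose measure $\nu$ is concentrated on $\phi$, up to phases. This would imply $\la\cN\ra=o(N)$, a contradiction.

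In case (b), $\phi$ is isolated. So there is $\beta$ with $1-\beta\in C_c^\infty(\R^{n_0})$ that vanishes on $\mathcal O$ and equals $1$ on $m(\cM\setminus\{\phi\})$. The same argument applies to $H_N^-+N\beta(Y)^2$. The variable $Y$ is bounded and changes $\cN$ by at most one, so its commutator with $\theta_2(\cN/\delta_0N)$ has norm $O(1/N)$. By the Fourier representation of $\beta$, the same is true of $\beta(Y)$. As $\beta(Y)\Psi=0$, we get $\|\beta(Y)\Psi^{(2)}\|=O(1/N)$. In both cases,
\begin{equation}\label{many}
\la\widetilde H-N\eGP\ra_{\Psi^{(2)}}\ge cN\|\Psi^{(2)}\|^2-O(1/N).
\end{equation}

\medskip\noindent\textbf{Localization error.}
Let $\Psi_n=\one(\cN=n)\Psi$. The difference between $\la\widetilde H\ra_\Psi$ and $\sum_\alpha\la\widetilde H\ra_{\Psi^{(\alpha)}}$ is at most
\[
\frac{C}{(\delta_0N)^2}\sum|\la\Psi_n,\widetilde H\Psi_{n'}\ra| ,
\]
where the sum runs over $n,n'\ge\delta_0N/2$ with $1\le|n-n'|\le2$. The operator $\sum_ih_i$ commutes with $\cN$. All other terms of $\widetilde H$, except $\cV=\sum_{i<j}v_{ij}$, have norm $O(N)$ and contribute $O(1/N)$.

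Let $\cV_\sP=\sum(\sP v\sP)_{ij}$ and $\cV_\sQ=\sum(\sQ v\sQ)_{ij}$. Both are non-negative, and $\cV_\sQ$ commutes with $\cN$. For $H_N^-$ we have $\|v\|_1\le CN^{1/4}$, so $\cV_\sP\le CN^{9/4}$. Hence
\[
\sum_n\la\cV_\sQ\ra_{\Psi_n}=\la\cV_\sQ\ra_\Psi\le2\la\cV+\cV_\sP\ra_\Psi\le CN^{9/4}.
\]
Every off-diagonal matrix element of $\cV$ contains at least one factor $\sP$. By the Cauchy--Schwarz inequality, $\cV$ contributes at most
\[
C_{\delta_0}N^{1/4}\|\one(\cN\ge\delta_0N/2)\Psi\|\le C_{\delta_0}N^{-1/4}\big(1+\la\cN\ra_{\Psi^{(1)}}+N\|\Psi^{(2)}\|^2\big).
\]
By Lemma \ref{lem:Bog}(b), this is absorbed by \eqref{few} and \eqref{many}. We obtain \eqref{low}, with a smaller $c$.
\end{proof}

The next lemma removes the penalty. It holds whether or not the minimisers are degenerate.

\begin{lemma}\label{lem:Melin}
Let $\mathcal A\subset\R^{n_0}$ be closed. If $\Psi_N$ is normalised and vanishes unless $Y\in\mathcal A$, then
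\[
\liminf_{N\to\infty}\la H_N^--N\eGP\ra_{\Psi_N}\ge\inf\{\eB(\phi):\phi\in\cM,\ m(\phi)\in\mathcal A\}.
\]
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that the left side is a limit and is not $+\infty$. Fix $R\ge1$. Take a smooth real function $\beta_N$ on $\R^{n_0}$, supported in the ball of radius $R/\sqrt N$, with $\|\beta_N\|_2=1$ and $\|\nabla\beta_N\|_2^2\le CN/R^2$. Put $\Psi_{N,y}=\beta_N(Y-y)\Psi_N$. Then $\int\|\Psi_{N,y}\|^2dy=1$, and by the IMS formula
\[
\int\la H_N^-\ra_{\Psi_{N,y}}\,dy\le\la H_N^-\ra_{\Psi_N}+CR^{-2}.
\]
So for some $y_N$, the normalised multiple $\Psi'_N$ of $\Psi_{N,y_N}\ne0$ has energy at most $\la H_N^-\ra_{\Psi_N}+CR^{-2}$. Along a subsequence $y_N\to y\in\mathcal A$. Proposition \ref{prop:lead}, applied to $\Psi_N'$, shows that $y=m(\phi)$ for some $\phi\in\cM$. On the support of $\Psi'_N$ we have $N|Y-y_N|^2\le R^2$. Proposition \ref{prop:low}(a) with $\epsilon=R^{-4}$ now gives
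\[
\lim\la H_N^--N\eGP\ra_{\Psi_N}\ge\eB(\phi)-\vartheta-CR^{-2}.
\]
The constant $C$ does not depend on $R$ or $\phi$. Let $\vartheta\to0$ and $R\to\infty$.
\end{proof}

\subsection{Validity of the Bogoliubov correction}

We now prove parts (ii) and (iii) of Theorem \ref{thm:main}.

\medskip\noindent\textbf{Lower bound on the eigenvalues.}
Let $\Lambda<\Lambda_J$. Fewer than $J$ pairs $(\phi,\mathbf n)$ have level at most $\Lambda$. So the minimisers with $\eB\le\Lambda$ form a finite set $\{\phi^{(1)},\dots,\phi^{(n)}\}$, possibly empty, and they are non-degenerate. Let $J_\alpha$ be the number of such pairs belonging to $\phi^{(\alpha)}$. Then $\sum J_\alpha<J$.

Take a smooth partition $\sum_{\alpha=0}^n\beta_\alpha^2=1$ on $\R^{n_0}$. For $\alpha\ge1$, we require that $\beta_\alpha=1$ near $m(\phi^{(\alpha)})$ and that it is supported in a ball as in Proposition \ref{prop:low}(b). By Lemma \ref{lem:Melin}, uniformly in $\Psi$,
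\[
\la H_N^--N\eGP\ra_{\beta_0(Y)\Psi}\ge(\Lambda-o(1))\|\beta_0(Y)\Psi\|^2 .
\]
By Lemma \ref{lem:Bog}(c), for large $M$ the operator $\eB(\phi^{(\alpha)})+\bD_M$ is at least $\Lambda$ on a subspace of codimension at most $J_\alpha$. We require that $(\beta_\alpha(Y)\Psi)^{(1)}$ lies in this subspace. Then \eqref{low} gives
\[
\la H_N^--N\eGP\ra_{\beta_\alpha(Y)\Psi}\ge(\Lambda-C\vartheta)\|\beta_\alpha(Y)\Psi\|^2 .
\]
If the energy condition in Proposition \ref{prop:low} fails, this bound is trivial. We have imposed fewer than $J$ linear conditions on $\Psi$. The IMS formula and the min-max principle yield $\liminf(E_{N,J}-N\eGP)\ge\Lambda-C\vartheta$. Let $\vartheta\to0$ and $\Lambda\uparrow\Lambda_J$.

\medskip\noindent\textbf{Upper bound on the eigenvalues.}
Let $\Lambda>\Lambda_J$. Choose $J$ pairs with level below $\Lambda$, and group them by their minimisers $\phi^{(\alpha)}$ into groups of size $J_\alpha$. By Lemma \ref{lem:Bog}(c) and (d), there is a $J_\alpha$-dimensional space of vectors $\xi$ as in Proposition \ref{prop:up} on which $\eB(\phi^{(\alpha)})+\bD<\Lambda$.

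By Lemma \ref{lem:Melin}, $H_N^+-N\eGP+C_1\ge0$ for some constant $C_1$. Non-negative quadratic forms on a finite dimensional space that are pointwise bounded are equicontinuous. So the bound of Proposition \ref{prop:up} is uniform on the unit sphere of each of these spaces.

Multiply the corresponding trial states by $\beta_\alpha(Y)$, where the smooth functions $\beta_\alpha$ have disjoint supports, equal $1$ near $m(\phi^{(\alpha)})$, and belong to a smooth quadratic partition of unity. By \eqref{Z}, this changes the states by $o(1)$ in norm. By the IMS formula, it raises the expectation of $H_N^+-N\eGP+C_1$ by at most $O(1/N)$. The resulting spaces are mutually orthogonal, also with respect to the form of $H_N^+$. Their sum has dimension $J$. Hence $\limsup(E_{N,J}-N\eGP)\le\Lambda$, and (ii) follows.

\medskip\noindent\textbf{Convergence of density matrices.}
Let $\Psi_N$ be as in (iii). By Proposition \ref{prop:lead}, \eqref{deF} holds along a subsequence, with $\nu$ concentrated on the GP minimisers. The phases drop out of \eqref{deF}, so we may regard $\nu$ as a measure on $\cM$.

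Suppose that $\eB(\phi)>\Lambda_1$. The map $m$ is a homeomorphism from $\cM$ onto its image. So there is a closed ball around $m(\phi)$ on whose preimage in $\cM$ we have $\eB\ge\Lambda_1+c$. Take a smooth partition $\beta_0^2+\beta_1^2=1$ with $\beta_1$ supported in this ball and equal to $1$ near its centre. By the IMS formula and Lemma \ref{lem:Melin},
\[
\Lambda_1+o(1)=\la H_N-N\eGP\ra_{\Psi_N}\ge\Lambda_1+c\|\beta_1(Y)\Psi_N\|^2-o(1).
\]
Hence $\int\beta_1(m(u))^2d\nu(u)=0$, and $\phi\notin\operatorname{supp}\nu$. This completes the proof of Theorem \ref{thm:main}. \qed

\begin{remark}\label{rem:tail}
The decay in $(A_2)$ cannot be weakened to $\int_{|x|>R}V_{\sigma\tau}=O(1/R)$. Suppose that $V_{\sigma\tau}(x)=b_{\sigma\tau}|x|^{-4}$ for large $|x|$. Then $|\widehat\omega(p)-g|\le C(1+|p|)/N$, and
\[
N(\widehat\omega(p)-g)\to-b\int\frac{1-\cos(p\cdot x)}{|x|^4}\,dx=-\pi^2b|p| .
\]
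The only step of the proof that changes is the second formula in \eqref{omega}, which enters in $\la\chi_0,A\chi_0\ra$. Theorem \ref{thm:main} then holds with $\eB(\phi)$ replaced by
\[
\eB(\phi)-\frac{\pi^2}2\sum_{\sigma,\tau}c_\sigma c_\tau b_{\sigma\tau}\la\rho_\sigma,\sqrt{-\Delta}\,\rho_\tau\ra ,
\]
which is not determined by the scattering lengths.
\end{remark}

\section{Proof of Theorem \ref{thm:misc}}\label{sec:misc}

If $(g_{\sigma\tau})$ is positive semi-definite, then both terms in \eqref{Taylor} are non-negative, and the first vanishes only at $\phi$, up to phases. Moreover $B\ge0$. So $\cM=\{\phi\}$ and $\phi$ is non-degenerate.

\medskip\noindent\textbf{Optimal condensation.}
Apply Proposition \ref{prop:low}(b) with $\vartheta=1/4$ and a ball $\mathcal O$ containing the whole range of $Y$. By Lemma \ref{lem:Bog}(b) and $\cN\le N$, we obtain
\begin{equation}\label{opt}
H_N^-\ge N\eGP+c_0\cN-C
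\end{equation}
for some $c_0\in(0,1]$. For states with energy above $N(\eGP+1)$, and for bounded $N$, this is trivial. Since $H_N\ge H_N^-$, part (i) follows.

\medskip\noindent\textbf{Ground state convergence.}
For large $N$, \eqref{opt} gives $H_N^--N\eGP\ge c_0\cN/2$ on the subspace $\cN\ge\delta_0N$. We repeat the proof of \eqref{low} with this bound in place of \eqref{many}. By Theorem \ref{thm:main}, $\la H_N^-\ra_{\Psi_N}\le N\eGP+\eB(\phi)+o(1)$. So for each $\vartheta$ and large $N$,
\[
\la\bD_1\ra_{\Psi_N^{(1)}}+\la\cN+1\ra_{\Psi_N^{(2)}}\le C\vartheta ,
\]
with $C$ independent of $\vartheta$. By \eqref{diag}, $\bD_1\xi^s=0$, and $\cN+1\le C\bD_1$ on $\{\xi^s\}^\perp$. Also $1-\theta_1\le\theta_2$. Hence the component of $\cU_N\Psi_N$ orthogonal to $\xi^s$ has $(\cN+1)$-expectation at most $C\vartheta$. Letting $\vartheta\to0$ proves the convergence in (ii). Finally $a(u)=b((1+s)X^{-1/2}u)-b^*(sX^{-1/2}u)$ for real $u$, so $\la\cN\ra_{\xi^s}=\Tr[s^2X^{-1}]$. \qed

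\appendix
\section{One- and two-body estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:ks}]
Since $\phi_\sigma\phi_\tau\in L^2\cap L^\infty$, \eqref{heat} gives $\|e^{-th}B\|_{\fS^2}\le Ct^{-3/4}e^{-ct}$. By interpolation, $\|e^{-th}B\|_{\fS^4}\le Ct^{-3/8}e^{-ct}$. Integrating in $t$, we find $k\in\fS^2$, $h^{-4/5}B\in\fS^2$ and $h^{-2/5}B\in\fS^4$.

The operator $E^2$ is defined by the closed form $\|hu\|^2+2\la h^{1/2}u,Bh^{1/2}u\ra$ on $D(h)$. Put $R_t=(h+2B+t^2h^{-1})^{-1}$ and $R_t^0=h(h^2+t^2)^{-1}$. Then $(E^2+t^2)^{-1}=h^{-1/2}R_th^{-1/2}$ and $R_t^0-R_t=2R_t^0BR_t$. The formula $E=\frac2\pi\int_0^\infty E^2(E^2+t^2)^{-1}dt$ therefore gives
\begin{equation}\label{sformula}
s=\frac2\pi\int_0^\infty(h^2+t^2)^{-1}B\;t^2R_th^{-1}\,dt .
\end{equation}
We claim that $\|t^2R_th^{-1}\|\le C$. For $t\ge2\|B\|$ this follows from the resolvent identity, since $\|R_t^0\|\le1/(2t)$ and $\|t^2R_t^0h^{-1}\|\le1$. For $t<2\|B\|$, put $\theta=t^2/(4\|B\|^2)$. As $h+2B\ge0$,
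\[
R_t^{-1}\ge\theta(h-2\|B\|)+t^2h^{-1}\ge2t\sqrt\theta-2\theta\|B\|=\frac{t^2}{2\|B\|},
\]
and the claim follows. Since $\|h^{9/10}(h^2+t^2)^{-1}\|\le C(1+t)^{-11/10}$, \eqref{sformula} shows that $s\in\fS^2$ and $h^{1/2}s\in\fS^4$.

The identity $h^{1/2}X=Eh^{-1/2}$ gives $XhX=h+2B$ as forms, and $\ker X=\ker(h+2B)$. This is the second equation in \eqref{Riccati}; the first is immediate from \eqref{Eks}. In the eigenbasis of $h$ they give $(k-s)_{mn}=2(shs)_{mn}/(\mu_m+\mu_n)$. Hence $h(k-s)\in\fS^2$, and symmetrising in $m,n$ gives the equality of the two traces.

Along a convergent sequence, Duhamel's formula shows that $e^{-th}Q$ converges as a map from $L^2$ to $L^2\cap L^\infty$. All the bounds above are uniform. By dominated convergence, $k$ and $s$ converge in $\fS^2$, and $h^{1/2}s$ converges in $\fS^4$. This proves the continuity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:2body}]
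Let $\chi=e\otimes e'$ with $\sh\chi=\mu\chi$. The factors are bounded by $C_K$ in $L^\infty$ and in the form norm. As a one-body operator,
\[
W\chi=\int_0^\infty e^{-th_\sigma}Q_\sigma\,e\,(\omega*\cdot)\,e'\,Q_\tau e^{-th_\tau}\,dt .
\]
The operator $e(\omega*\cdot)e'$ has norm at most $C_K$, and $\|(h^>)^{1/2}e^{-th}\|\le t^{-1/2}e^{-tM}$. This gives the second bound in (a). The same formula shows that $(\sqrt{c_\sigma c_\tau}W\chi_0)_{\sigma,\tau}\to k$ weakly.

The scattering equation gives
\begin{equation}\label{r}
\sh(\eta_N\chi)=\omega\chi-r_\chi,\qquad r_\chi=2\nabla_x\eta_N\cdot(\kappa_\sigma\nabla_x-\kappa_\tau\nabla_y)\chi-\mu\eta_N\chi .
\end{equation}
Hence, with $\zeta_\chi=\sP\eta_N\chi$,
\begin{equation}\label{Wchi}
W\chi=\eta_N\chi-\zeta_\chi+Gr_\chi .
\end{equation}
We show that each term is bounded, and that it converges when $e,e'$ converge in $L^\infty$ and in the form norm. This is the case for $\chi=\chi_0$, and for all $\chi$ when $\phi^N=\phi$.

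By \eqref{w}, Hardy's inequality and dominated convergence, multiplication by $\eta_N$ is uniformly bounded and strongly convergent from $L^2_xH^1_y$ to $L^2$, and from $L^2$ to $H^{-1}$. In particular $\eta_N\chi$ converges in $L^2$. Moreover,
\[
\nabla_x\eta_N\cdot\nabla e(x)\,e'(y)=-\operatorname{div}_y\big(\eta_N\nabla e(x)\,e'(y)\big)+\eta_N\nabla e(x)\cdot\nabla e'(y),
\]
and similarly with $x$ and $y$ exchanged. So $r_\chi$ converges in $H^{-1}(\R^6)$, and $Gr_\chi$ converges in the form domain of $\sh$.

The function $\zeta_\chi$ is a linear combination of three products, such as $[e\,(\eta_N*(e'\phi_\tau))]\otimes\phi_\tau$. Since $e'\phi_\tau\in L^1\cap L^\infty$, the convolution and its gradient converge uniformly. So $\zeta_\chi$ converges in the form domain, and its factors converge in $L^\infty$. This proves $\|W\|\le C_K$ and the first part of (b). It also proves (c), because $(1-\beta)\eta_N$ and its gradient converge boundedly.

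Finally, let $\chi'$ be another basis vector. From \eqref{Wchi} and \eqref{r},
\begin{align*}
\la\chi',D\chi\ra&=\la\omega\chi',W\chi-\eta_N\chi\ra=-\la\omega\chi',\zeta_\chi\ra+\la W\chi',r_\chi\ra\\
&=\la r_{\chi'},Gr_\chi\ra+\la\zeta_{\chi'},\sh\zeta_\chi\ra-\la\omega\chi',\zeta_\chi\ra-\la\zeta_{\chi'},\omega\chi\ra+\la\eta_N\chi',r_\chi\ra .
\end{align*}
The first four terms are bounded and convergent by the above. The last one equals
\[
\iint\nabla_x(\eta_N^2)\cdot\chi'\,(\kappa_\sigma\nabla_x-\kappa_\tau\nabla_y)\chi-\mu\iint\eta_N^2\chi'\chi .
\]
We integrate by parts in $y$ in the term with $\kappa_\sigma$, and in $x$ in the term with $\kappa_\tau$. This leaves integrals of $\eta_N^2(x-y)$ against products of one-variable functions in $L^1\cap L^2$. They are bounded and convergent, since $\eta_N^2\le\fa^2|x|^{-2}\in L^1+L^\infty$. For $\chi=\chi'=\chi_0$ the result is $\frac{\kappa_{\sigma\tau}}2\iint\eta_N^2\nabla\rho_\sigma\cdot\nabla\rho_\tau$. Thus $\|D\|\le C_K$, and $\la\chi_0,D\chi_0\ra$ converges to \eqref{Dst}. The same estimates with $\eta$ in place of $\eta_N$ show that \eqref{Dst} is continuous in $\phi$.
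\end{proof}

\end{document}
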